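\documentclass[a4paper,11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newcommand{\irr}{\operatorname{irr}}
\newcommand{\gon}{\operatorname{gon}}
\newcommand{\cg}{\operatorname{cov.gon}}
\newcommand{\mw}{\operatorname{mw}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\Nklt}{\operatorname{Nklt}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\per}{\operatorname{per}}

\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\bfL}{{\boldsymbol{L}}}
\newcommand{\bfM}{{\boldsymbol{M}}}

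\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Sparse complete intersections, gonality and mixed volumes]
{Sparse complete intersections, covering gonality and mixed volumes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the covering gonality and the degree of irrationality of a
nondegenerate complete intersection in a torus, with arbitrary
full-dimensional Newton polytopes, agree up to a dimensional constant with the
least mixed volume of a lattice projection of these polytopes. The constant
tends to one as the lattice widths grow, whatever the shapes and relative sizes
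of the polytopes. This solves the sparse form of a problem of Bastianelli,
De Poi, Ein, Lazarsfeld and Ullery, and follows from a bound for complete
intersections in an arbitrary smooth projective variety.
\end{abstract}

\maketitle

\section{Introduction and statement of the results}

Given an irreducible complex variety $Z$ of dimension $m\geq1$, there are two
standard ways of extending to it the notion of gonality of a curve. The
\emph{degree of irrationality} $\irr(Z)$ is the least degree of a dominant
rational map $Z\dashrightarrow\P^m$. The \emph{covering gonality} $\cg(Z)$ is
the least $r$ such that a general point of $Z$ lies on a curve whose smooth
projective model has gonality at most $r$. Both are birational invariants, both
equal the gonality when $m=1$, and
\begin{equation}\label{cgirr}
\cg(Z)\leq\irr(Z),
\end{equation}
see \cite{BDELU17} and the survey \cite{CM25}. Any explicit map gives an upper
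bound. The difficulty lies in proving that no much better map exists.

The basic case is that of a smooth complete intersection $Z\subset\P^n$ of
hypersurfaces of degrees $d_1,\ldots,d_k$. A linear projection shows that
$\irr(Z)\leq d_1\cdots d_k$, whereas a direct use of the canonical bundle only
gives a lower bound of the order of $d_1+\ldots+d_k$. For curves with
$2\leq d_1\leq\ldots\leq d_{n-1}$, Lazarsfeld proved that
$\gon(Z)\geq(d_1-1)d_2\cdots d_{n-1}$ (\cite[Exercise 4.12]{Laz97}, see also
\cite{HLU20}). Problem 4.1 in \cite{BDELU17} asks for multiplicative bounds of
this kind in every dimension. After partial results in \cite{Che24,LSU23}, Chen,
Church and Zhao gave the following answer for general equations.

\begin{theorem}[Theorem B in \cite{CCZ24}]\label{dense}
If $Z\subset\P^n$ is a general complete intersection of dimension $m=n-k$ and
degrees $d_1,\ldots,d_k\geq m$, then
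$$\cg(Z)\geq\big(d_1-2(m+1)\sqrt{d_1}\big)(d_2-m+1)\cdots(d_k-m+1)+1.$$
\end{theorem}

So both invariants are asymptotic to the B\'ezout number. Our purpose is to
solve the same problem for sparse systems, where the degrees are replaced by
Newton polytopes. Let $1\leq k<n$, let
\begin{equation}\label{fi}
f_1,\ldots,f_k\in\C[t_1^{\pm1},\ldots,t_n^{\pm1}]
\end{equation}
be Laurent polynomials with Newton polytopes $P_1,\ldots,P_k\subset\R^n$, and
let $Z$ be their zero set in the torus $\T=(\C^*)^n$. For $u\in\R^n$, write
$f_i^u$ for the sum of the terms of $f_i$ whose exponents minimize
$\langle u,\cdot\rangle$. We call \eqref{fi} \emph{nondegenerate} if, for all
$u\in\R^n$ and $i\leq k$, the differentials of $f_1^u,\ldots,f_i^u$ are linearly
independent at each of their common zeroes in $\T$. This holds for general
coefficients, whatever the supports (\cite{Kho77}).

The number of equations is smaller than $n$, so the polytopes have no mixed
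volume of their own. The role of the B\'ezout number is played by the following
integer.

\begin{definition}
The \emph{mixed width} of $P_1,\ldots,P_k$ is
$$\mw(P_1,\ldots,P_k):=\min_\pi\, MV\big(\pi(P_1),\ldots,\pi(P_k)\big),$$
where $\pi:\R^n\to\R^k$ runs over the linear maps with $\pi(\Z^n)=\Z^k$, and the
mixed volume $MV$ is normalized to be $1$ on $k$ copies of the standard simplex.
\end{definition}

For $k=1$ this is the usual lattice width. If $P_i$ is $d_i$ times the standard
simplex, it equals $d_1\cdots d_k$. In general it depends on the relative
position of the polytopes, as we can see in an example to which we will return
several times.

\begin{example}\label{running}
Suppose that $P_i=[0,a_{i1}]\times\ldots\times[0,a_{in}]$. By multilinearity,
$$MV\big(\pi(P_1),\ldots,\pi(P_k)\big)=\sum_{|J|=k}|\det\pi_J|\,\per(A_J),$$
where $\pi_J$ and $A_J$ consist of the columns of $\pi$ and of $A=(a_{ij})$
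indexed by $J$. So the mixed width is the least permanent of a $k\times k$
submatrix of $A$. In particular, for $n=3$, $k=2$ and
$$P_1=[0,a]\times[0,a]\times[0,a^2],\qquad P_2=[0,a^2]\times[0,a^2]\times[0,a],$$
the permanents are $2a^3$, $a^4+a^2$ and $a^4+a^2$. Hence $\mw(P_1,P_2)=2a^3$,
although the product of the two lattice widths is only $a^2$.
\end{example}

Here is the sparse counterpart of Theorem \ref{dense}.

\begin{theorem}\label{sparse}
Let $f_1,\ldots,f_k$ be a nondegenerate sequence as in \eqref{fi} whose Newton
polytopes are $n$-dimensional, and set $w:=\mw(P_1,\ldots,P_k)$. Then $Z$ is
irreducible, and:
\begin{enumerate}
\item $n^{-2kn^2}\,w\leq\cg(Z)\leq\irr(Z)\leq w$.
\item Let $W\geq1$ be a real number. If each $P_i$ contains $\delta_i+WQ_i$ for
some $\delta_i\in\R^n$ and some $n$-dimensional integral polytope $Q_i$, then
$$\cg(Z)\geq\Big(1-\frac{kn^2}{\sqrt W}\Big)\,w.$$
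\end{enumerate}
\end{theorem}

The hypothesis in (2) only requires the polytopes not to be flat, and we obtain
an asymptotic formula which is uniform in all the data.

\begin{corollary}\label{width}
In the situation of Theorem \ref{sparse}, if every $P_i$ has lattice width at
least $\ell$, then
$$\Big(1-\frac{C_n}{\sqrt\ell}\Big)\,w\leq\cg(Z)\leq\irr(Z)\leq w,
\qquad\text{with }C_n=n^3\sqrt{n\cdot n!}.$$
\end{corollary}

For instance, the gonality of every nondegenerate curve with the polytopes
$P_1,P_2$ of Example \ref{running} lies between $(1-18/\sqrt a)\,2a^3$ and
$2a^3$. The latter is the degree of the coordinate function $t_3$.

\begin{remark}
Some hypothesis on the coefficients is necessary, as there are rational plane
curves of every degree. An error term is necessary as well: a nondegenerate
plane curve of degree $d\geq2$ has $w=W=d$ and gonality $d-1$. We do not know
whether the relative error $W^{-1/2}$ can be lowered to $W^{-1}$, and we have
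not tried to optimize the constants.
\end{remark}

Several cases of this problem have been studied before. For $n=2$, the gonality
of a nondegenerate curve is known exactly, and it differs from the lattice width
by at most one (\cite{Kaw16,CC17}). For hypersurfaces in high multiples of a
fixed ample class, the growth of the degree of irrationality is governed by the
minimal fibering degree of \cite{LSU23}, which on a toric variety is the lattice
width (\cite{LS23}). The covering gonality of hypersurfaces in products of
projective spaces is treated in \cite{Hia26}.

For $k\geq2$ the nearest work is \cite{CCZ24}. Its authors degenerate a general
equation into a product of two others, and they point out that this method also
gives bounds in other ambient varieties and for different ample classes. Theorem
\ref{sparse} applies to every nondegenerate system, does not need the $P_i$'s to
be decomposable or to be multiples of fixed polytopes, and identifies the
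leading term. We are not aware of an earlier result giving even the order of
magnitude of these invariants for arbitrary polytopes, already for curves in
$(\C^*)^3$.

\smallskip
The lower bounds come from a statement in which no torus action is involved. Let
$Y$ be a smooth projective variety, $x\in Y$, and $\bfM=(M_1,\ldots,M_j)$ a
nonempty sequence of nef line bundles. For a $j$-dimensional subvariety $V$
(always irreducible), write $V\cdot\bfM:=V\cdot M_1\cdots M_j$. We define the
\emph{covering degrees}
\begin{equation}\label{omega}
\omega_{Y,x}(\bfM):=\min\{V\cdot\bfM:\ x\in V\subset Y,\ \dim V=j\},\qquad
\omega_Y(\bfM):=\sup_{x\in Y}\omega_{Y,x}(\bfM),
\end{equation}
both being $+\infty$ if $j>\dim Y$. For a single ample bundle, this is the
covering degree of \cite{CCZ24}. The morphism defined by a globally generated
line bundle $H$ will be denoted by $\phi_H$, and numerical equivalence by
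$\equiv$.

\begin{definition}\label{wide}
Let $W\geq1$. A nef line bundle $L$ is \emph{$W$-wide at $x$} if
$L\equiv WH+E$, where $H$ is a globally generated line bundle such that $x$ is
isolated in its fiber under $\phi_H$, and $E$ is an effective $\R$-divisor whose
support misses $x$.
\end{definition}

\begin{theorem}\label{general}
Let $X$ be a smooth projective variety of dimension $n$, and
$\bfL=(L_1,\ldots,L_k)$ a sequence of big and globally generated line bundles,
$1\leq k<n$. Let $X=Y_0\supset Y_1\supset\ldots\supset Y_k$, with $Y_i$ a smooth
divisor in the linear system of $L_i|_{Y_{i-1}}$. Assume either that $W=1$, or
that each $L_i$ is $W$-wide at some point of $Y_k$, and set
\begin{equation}\label{kappa}
\kappa:=\max\big\{n^{-2n^2},\,1-n^2/\sqrt W\big\}.
\end{equation}
Then $Y_k$ is irreducible, and:
\begin{enumerate}
\item $\cg(Y_k)\geq\kappa^k\,\omega_X(\bfL)$.
\item $\omega_{Y_k}(\bfM)\geq\kappa^k\,\omega_X(\bfL,\bfM)$ for every sequence
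$\bfM$ of $j$ nef line bundles on $X$, $1\leq j\leq n-k$.
\end{enumerate}
\end{theorem}

The passage from gonality to degrees of curves follows \cite{BDELU17,CCZ24}. The
new step is the way in which those degrees are bounded. Let $C$ be a curve moving
in a divisor $Y'\in|L|$ of $Y$, and cut it with an auxiliary hypersurface $G$. By
the residue theorem, $K_Y+L+G$ does not separate the points of $C\cap G$. This
condition is symmetric in $L$ and $G$, and a vanishing theorem allows us to read
it on $G$ instead of $Y'$. The given equation is thus exchanged for one that we
may take very general and of arbitrarily large degree. On such a hypersurface,
covering subvarieties of small degree are cut out by subvarieties of $Y$. The
degree of $G$ cancels at the end, and this is why the estimates are uniform.

In Section \ref{tools} we collect the facts we need on covering degrees, residues
and separation of points. Theorem \ref{general} is proven in Section
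\ref{secgeneral}. In Section \ref{secsparse} we compute the covering degrees of
a toric variety, and deduce Theorem \ref{sparse} and Corollary \ref{width}.

\section{Background and auxiliary tools}\label{tools}

Throughout this section $Y$ is a smooth complex projective variety of dimension
$d\geq1$. A property holds at a \emph{very general} point if it holds outside a
countable union of proper closed subsets. We will often use that a variety is
never equal to such a union. Restrictions of line bundles are omitted from the
notation when no confusion can arise.

\subsection{Covering degrees}
The numbers \eqref{omega} are symmetric and homogeneous in the $M_i$'s, and they
do not decrease when a nef bundle is added to one of them.

\begin{lemma}\label{basic}
Let $\bfM=(M_1,\ldots,M_j)$ be nef, with $1\leq j\leq d$.
\begin{enumerate}
\item $\omega_Y(\bfM)$ is finite, and
$\Xi:=\{x\in Y:\omega_{Y,x}(\bfM)<\omega_Y(\bfM)\}$ is a countable union of
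proper closed subsets.
\item If $Y'\subset Y$ is a smooth prime divisor and $x$ is a very general point
of $Y'$, then $\omega_{Y,x}(\bfM)\geq\min\{\omega_Y(\bfM),\omega_{Y'}(\bfM)\}$.
\item If $H$ is ample, then
$\omega_Y(\bfM)=\lim_{m\to\infty}m^{-j}\,\omega_Y(mM_1+H,\ldots,mM_j+H)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) As the $M_i$'s are nef, the set $\{x:\omega_{Y,x}(\bfM)\leq c\}$ is the union
of the supports of the effective $j$-cycles of $\bfM$-degree at most $c$. The
Chow varieties of $Y$ have countably many irreducible components. On each of them
the degree is constant, and the cycles sweep out a closed subset of $Y$. So this
set is a countable union of closed subsets. These sets cover $Y$ as $c$ runs over
the integers, hence one of them equals $Y$. The least such $c$ is
$\omega_Y(\bfM)$, and $\Xi$ is the set corresponding to $c-1$.

(2) Write $\Xi=\bigcup_i\Xi_i$ with the $\Xi_i$'s irreducible, closed and proper.
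Those different from $Y'$ do not contain $Y'$, so $x$ lies in none of them. If
$V\ni x$ satisfies $V\cdot\bfM<\omega_Y(\bfM)$, then $V\subset\Xi$. So $V$ is
contained in some $\Xi_i$, which must be $Y'$. By (1) applied to $Y'$, we get
$V\cdot\bfM\geq\omega_{Y'}(\bfM)$.

(3) Every term of the sequence is at least $\omega_Y(\bfM)$. For the other
inequality, take a point $x$ at which all the suprema involved are attained, and
test with a subvariety $V\ni x$ such that $V\cdot\bfM=\omega_Y(\bfM)$.
\end{proof}

The condition in Definition \ref{wide} is open in $x$, it implies that $L$ is
big, and it is preserved by restriction to a smooth subvariety through $x$.

\begin{lemma}\label{cut}
Let $\bfM$ be a nonempty sequence of nef line bundles.
\begin{enumerate}
\item If $L$ is $W$-wide at $x$, then
$\omega_{Y,x}(L,\bfM)\geq W\omega_{Y,x}(\bfM)$ and
$\omega_Y(L,\bfM)\geq W\omega_Y(\bfM)$.
\item If $H$ is very ample and $G\in|H|$ is smooth and irreducible, then
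$\omega_Y(H,\bfM)\geq\omega_G(\bfM)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V\ni x$ have dimension $j+1$, with $j$ the length of $\bfM$. In (1) we have
$V\cdot L\cdot\bfM\geq W\,V\cdot H\cdot\bfM$, as $V$ is not contained in the
support of $E$. Since $\phi_H(V)$ is not a point, some member of $|H|$ passes
through $x$ and does not contain $V$. It cuts on $V$ an effective cycle with a
component through $x$, so $V\cdot H\cdot\bfM\geq\omega_{Y,x}(\bfM)$. The second
inequality follows by moving $x$ to a very general point. In (2) take $x\in G$.
Cut $V$ with $G$ if $V\not\subset G$, and as before otherwise. In both cases the
component through $x$ lies in $G$.
\end{proof}

\begin{example}
The polytopes $P_1,P_2$ of Example \ref{running} correspond to
$L_1=\cO(a,a,a^2)$ and $L_2=\cO(a^2,a^2,a)$ on $X=(\P^1)^3$. Both are $a$-wide at
every point, with $H=\cO(1,1,1)$. Effective classes are sums of coordinate
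classes, so $\omega_X(L_1)=\omega_X(L_2)=a$ and $\omega_X(L_1,L_2)=2a^3$.
\end{example}

\subsection{Covering families and residues}\label{families}
A \emph{covering family} of $j$-folds on $Y$ consists of a smooth projective
morphism $\cV\to B$ with connected $j$-dimensional fibers $\cV_b$, over a smooth
variety $B$ of dimension $d-j$, and a dominant morphism $\ev:\cV\to Y$ which maps
each fiber birationally onto its image. For such a family we fix a dense open set
$U\subset\cV$ on which $\ev$ is \'etale and the map to $Y\times B$ is injective.

The covering gonality is the gonality of the general fiber of some covering
family of curves, see \cite[\S1]{BDELU17}. Likewise, $\omega_Y(\bfM)$ is the
$\bfM$-degree of the fibers of some covering family of $j$-folds. Indeed, a
minimizing subvariety through a very general point belongs to a component of a
Chow variety whose cycles sweep out $Y$, and whose general cycle is reduced and
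irreducible. One cuts this component with general hyperplanes down to dimension
$d-j$, resolves the total space, and shrinks the base.

We say that a line bundle $L$ \emph{separates} a finite set $\Gamma\subset Y$ if
the restriction $H^0(Y,L)\to H^0(\Gamma,L|_\Gamma)$ is onto. The next lemma is the
usual Cayley--Bacharach property of covering families
(cf.~\cite[\S1]{BDELU17}).

\begin{lemma}\label{residue}
Let $\widetilde\Gamma\subset\cV_b\cap U$ be a nonempty finite set, and
$\Gamma:=\ev(\widetilde\Gamma)$.
\begin{enumerate}
\item If $j=1$ and $\widetilde\Gamma$ is a reduced fiber of a morphism
$\cV_b\to\P^1$, then $K_Y$ does not separate $\Gamma$.
\item If $G_1,\ldots,G_j$ are effective divisors on $Y$ whose pull-backs to
$\cV_b$ meet transversally and exactly in $\widetilde\Gamma$, then
$K_Y+G_1+\ldots+G_j$ does not separate $\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Jacobian of $\ev$ gives a map
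$\ev^*K_Y|_{\cV_b}\to K_\cV|_{\cV_b}\simeq K_{\cV_b}$ which is an isomorphism
over $U$. In case (2), it turns a section $s$ of $K_Y+\sum G_i$ into a $j$-form
on $\cV_b$ with poles along the $\ev^*G_i$'s. The residue of this form at
$p\in\widetilde\Gamma$ is zero if and only if $s(\ev(p))=0$. The residues add up
to zero (\cite[Chapter 5, \S1]{GH78}), and $\ev$ is injective on
$\widetilde\Gamma$. So $s$ cannot be nonzero at exactly one point of $\Gamma$. In
case (1) we argue in the same way, after multiplying the form by a rational
function with polar divisor $\widetilde\Gamma$.
\end{proof}

\subsection{Separation of points}
Our reference for multiplier ideals is \cite[Chapter 9]{Laz04}. For an effective
$\Q$-divisor $D$ on $Y$, let $\lct_x(D)$ be its log canonical threshold at $x$.
We say that $D$ is \emph{lc} (resp.~\emph{klt}) at $x$ if $\lct_x(D)\geq1$
(resp.~$>1$). The set $\Nklt(D)$ where $D$ is not klt is the zero set of the
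multiplier ideal $\cJ(D)$. We will use three standard facts.
\begin{itemize}
\item \emph{Nadel vanishing} (\cite[\S9.4]{Laz04}). If $L-D$ is ample, then
$H^1(Y,\cO_Y(K_Y+L)\otimes\cJ(D))=0$. The same holds for $\cJ(\mathfrak a^c)$ if
$\mathfrak a\otimes H$ is globally generated and $L-cH$ is ample.
\item \emph{Semicontinuity} (\cite[\S9.5]{Laz04}). For an algebraic family
$(D_s)$ of effective $\Q$-divisors, the set of pairs $(x,s)$ with
$x\in\Nklt(D_s)$ is closed.
\item \emph{Koll\'ar--Bertini} (\cite[Example 9.2.29]{Laz04}). If $D_1$ is a
general member of a linear system and $0<c<1$, then $\cJ(D+cD_1)=\cJ(D)$ outside
the base locus.
\end{itemize}

\begin{lemma}\label{isolated}
If a finite set $\Gamma\subset\P^N$ consists of isolated points of the zero set
of some forms of degree $l$, then $\cO(m)$ separates $\Gamma$ for all $m\geq Nl$.
\end{lemma}

\begin{proof}
Let $\mathfrak a$ be the ideal sheaf generated by the forms. The zero set of
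$\cJ(\mathfrak a^N)$ equals that of $\mathfrak a$, so each point of $\Gamma$ is a
connected component of it. By Nadel vanishing,
$H^1(\P^N,\cO(m)\otimes\cJ(\mathfrak a^N))=0$, and the claim follows.
\end{proof}

For $n\geq2$ and $W\geq1$, let $\gamma\in(0,1)$ be the solution of
\begin{equation}\label{gamma}
\sum_{v=1}^n v\,\Big(\frac{\gamma}{W^{v-1}}\Big)^{1/v}=1.
\end{equation}
The left hand side is at most $n^2\gamma^{1/n}$, and also at most
$\gamma+\frac34n^2W^{-1/2}$. Hence
\begin{equation}\label{gammabounds}
\gamma\geq n^{-2n}\qquad\text{and}\qquad\gamma\geq1-\frac{3n^2}{4\sqrt W}.
\end{equation}

The following criterion is a variant of Theorem C in \cite{CCZ24}. We need it for
bundles which are not ample and with a hypothesis only at the points to be
separated, so we include a proof. The method is that of Angehrn and Siu
\cite{AS95}, as presented in \cite[\S6]{Kol97} and \cite[\S10.4]{Laz04}.

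\begin{proposition}\label{separation}
Assume that $d\leq n$. Let $L$ be globally generated and $W$-wide at every point
of a nonempty finite set $\Gamma\subset Y$, and put
$\alpha:=\min_{p\in\Gamma}\omega_{Y,p}(L)$. If $\#\Gamma<\gamma\,\alpha$, then
$K_Y+L$ separates $\Gamma$.
\end{proposition}

\begin{proof}
Set $r:=\#\Gamma$. The hypotheses pass to nonempty subsets, so by induction on
$r$ it suffices to find a section which is nonzero at exactly one point of
$\Gamma$.

As $\alpha>0$, no curve meeting $\Gamma$ is contracted by $\phi_L$. So the first
map $\phi:Y\to\overline Y$ in its Stein factorization is an isomorphism over a
neighborhood of $\phi(\Gamma)$, and $L=\phi^*\overline L$ with $\overline L$
ample. Fix an ample divisor $A_0$. For $m_0$ large the sheaf
$\phi_*\cO_Y(-A_0)\otimes\overline L{}^{\otimes m_0}$ is globally generated, and
therefore $m_0L\sim A_0+E_0$ with $E_0$ effective and disjoint from $\Gamma$. For
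a small rational $\varepsilon>0$, the $\Q$-divisor
$$A:=L-\varepsilon E_0\equiv(1-m_0\varepsilon)L+\varepsilon A_0$$
is ample. By Lemma \ref{cut}, a subvariety $V$ of dimension $v\geq1$ meeting
$\Gamma$ satisfies $V\cdot L^v\geq W^{v-1}\alpha$. Because of \eqref{gamma}, there
are rational numbers $\mu_v>v\,(r/(W^{v-1}\alpha))^{1/v}$ with
$\mu_1+\ldots+\mu_d<1$. If $\varepsilon$ is small enough, then for all such $V$
\begin{equation}\label{volume}
\mu_v^{\,v}\;V\cdot A^v>r\,v^v.
\end{equation}

For $v=d-1,\ldots,0$, we will construct an effective $\Q$-divisor
$D\equiv\lambda A$ with $\lambda\leq\mu_{v+1}+\ldots+\mu_d$ such that:
\begin{itemize}
\item[(i)] $\lct_p(D)\leq1$ for all $p\in\Gamma$, and the set $\Gamma_0$ of those
$p$ where equality holds is nonempty;
\item[(ii)] $\Nklt(D)$ has dimension at most $v$ at each point of $\Gamma_0$.
\end{itemize}
For $v=d-1$, the inequality \eqref{volume} with $V=Y$ provides an effective
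$D_1\equiv\mu_dA$ of multiplicity at least $d$ at every point of $\Gamma$. We take
$D=cD_1$, with $c=\max_{p\in\Gamma}\lct_p(D_1)\leq1$.

Suppose that $D$ has been constructed for some $v\geq1$. Let $V_1,\ldots,V_e$ be
the $v$-dimensional components of $\Nklt(D)$ which meet $\Gamma_0$, and let $V$ be
their union. Fix a log resolution $\nu:\widetilde Y\to Y$ of $D$. As $D$ is lc
near $\Gamma_0$, each $V_i$ is the image of a prime divisor
$F_i\subset\widetilde Y$ of log discrepancy zero.

Assume first that $\Gamma_0\not\subset V$. For $m$ large and divisible, pick
$D_1\in|mA|$ containing $V$ and missing $\Gamma_0\setminus V$. Then
$D+(\mu_v/m)D_1$ is not lc at any point of $V$, and it coincides with $D$ near
$\Gamma_0\setminus V$. So it satisfies (i) and (ii) for $v-1$.

Assume now that $\Gamma_0\subset V$. By \eqref{volume}, there is a rational
$\theta>v$ with $\mu_v^{\,v}\,V_i\cdot A^v>r\,\theta^v$ for all $i$. Take $m$ large
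and divisible, so that $c:=\mu_v/m<1$, the number $q:=\theta/c$ is an integer, and
$\cI_V(mA)$ is globally generated. By Serre vanishing, the sections of $mA$ which
vanish on all the $V_{i'}$ with $i'\neq i$ restrict on $V_i$ to a space of
dimension $m^v\,V_i\cdot A^v/v!+O(m^{v-1})$. Hence, for $m$ large, there is a
space $R_i$ of such sections which injects into $H^0(V_i,mA)$ and has
\begin{equation}\label{count}
\dim R_i>r\binom{q+v-1}{v}.
\end{equation}
Next choose a rational $\eta\in(0,1)$ so small that $(1-\eta)D$ is not lc at any
point of $\Gamma\setminus\Gamma_0$, and $q\,\eta\,\ord_{F_i}(D)\leq\theta-v$ for
all $i$.

\smallskip
\emph{Claim.} Given $x_1,\ldots,x_r\in V_i$, there is a nonzero $s_i\in R_i$ such
that, for every $h\in H^0(Y,\cI_{V_i}(mA))$, the divisor
$(1-\eta)D+c\dv(s_i+h)$ is klt at none of the points $x_1,\ldots,x_r$.

\smallskip
By semicontinuity, the tuples $(x_1,\ldots,x_r,[s_i])$ with this property form a
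closed subset of $V_i^r\times\P(R_i)$. Its projection to $V_i^r$ is closed, so we
may assume that the points are general in $V_i$. By \eqref{count}, there is a
nonzero $s_i\in R_i$ whose restriction to $V_i$ vanishes to order at least $q$ at
each of them. Let $x$ be one of these points, and $z_1,\ldots,z_v$ functions near
$x$ which restrict to local coordinates of $V_i$ centered at $x$. As $x$ is
general, there is $y\in F_i$ over $x$ at which $F_i\to V_i$ is smooth, and which
lies on no other component of $\nu^*D$ or of $K_{\widetilde Y/Y}$. If $z_0$ is a
local equation of $F_i$, then $z_0,z_1,\ldots,z_v$ are part of a system of
coordinates at $y$, and
$$\nu^*(s_i+h)\in(z_0)+(z_1,\ldots,z_v)^q.$$
Consider the monomial valuation giving weight $q$ to $z_0$ and weight $1$ to
$z_1,\ldots,z_v$. Its center on $Y$ contains $x$, and its log discrepancy with
respect to $(1-\eta)D+c\dv(s_i+h)$ is at most
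$$(q+v)-q\big(1-\eta\,\ord_{F_i}(D)\big)-cq=v+q\,\eta\,\ord_{F_i}(D)-\theta\leq0.$$
This proves the Claim.

\smallskip
Apply the Claim to the points of $\Gamma_0\cap V_i$, repeated if necessary, and
put $D_1:=\dv(s_1+\ldots+s_e+h)$ with $h\in H^0(Y,\cI_V(mA))$ general. Then
$(1-\eta)D+cD_1$ is klt at no point of $\Gamma_0$. On the other hand, $D_1$ is a
general member of a linear system whose base locus
$\bigcup_i\big(V_i\cap\{s_i=0\}\big)$ has dimension less than $v$, and $(1-\eta)D$
is klt near $\Gamma_0$. By Koll\'ar--Bertini, $\Nklt((1-\eta)D+cD_1)$ has
dimension less than $v$ near $\Gamma_0$. Let $c'\in(0,c]$ be the least number such
that $D':=(1-\eta)D+c'D_1$ is klt at no point of $\Gamma_0$. It is rational, and
$D'$ is lc at some point of $\Gamma_0$ and at no point of
$\Gamma\setminus\Gamma_0$. As $c'm\leq\mu_v$, the divisor $D'$ has the required
properties for $v-1$.

Finally, let $D$ be the divisor obtained for $v=0$. The zero set of
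$\cJ(D+\varepsilon E_0)$ contains $\Gamma$, and any $p\in\Gamma_0$ is a connected
component of it. Since $L-D-\varepsilon E_0\equiv(1-\lambda)A$ is ample, Nadel
vanishing gives a section of $K_Y+L$ which is nonzero at $p$ and vanishes on the
rest of $\Gamma$.
\end{proof}

\subsection{Bertini's theorem in families}
We will also need the following result of Benoist. It is Th\'eor\`eme 0.6(i) in
the arXiv version of \cite{Ben11}, applied to the finitely many flat families
which contain all the subvarieties of given dimension and bounded degree.

\begin{theorem}[\cite{Ben11}]\label{benoist}
Fix $N$, $\sigma\geq2$ and $e_0$. For every large enough $t$, a general
hypersurface of degree $t$ in $\P^N$ meets \emph{every} subvariety of dimension
$\sigma$ and degree at most $e_0$ in an irreducible and generically reduced
scheme of dimension $\sigma-1$.
\end{theorem}

\section{Proof of Theorem \ref{general}}\label{secgeneral}

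We begin by computing the covering degrees of a very general hypersurface of
large degree. When the ambient variety is a projective space, this follows from
the more precise Theorem B in \cite{CY25}.

\begin{proposition}\label{large}
Let $Y\subset\P^N$ be a smooth projective variety, $H=\cO_Y(1)$, and
$\bfM=(M_1,\ldots,M_j)$ a sequence of nef and big line bundles, with
$1\leq j<\dim Y$. If $t$ is large enough and $G$ is the section of $Y$ by a very
general hypersurface of degree $t$, then
$$\omega_G(\bfM)=t\,\omega_Y(H,\bfM).$$
\end{proposition}

\begin{proof}
By Bertini's theorem $G$ is smooth and irreducible, and Lemma \ref{cut}(2) gives
$\omega_G(\bfM)\leq t\,\omega_Y(H,\bfM)$. Take a covering family on $G$ computing
$\omega_G(\bfM)$, and let $V$ be the image of a very general fiber. In what
follows, $c_0,\ldots,c_3$ and $e_0$ depend only on $Y$, $H$ and $\bfM$.

Choose $c_1$ with $c_1M_i\sim H+E_i$ and $E_i$ effective for all $i$. As $V$ is
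contained in no $E_i$, replacing the factors one at a time we get
$$\deg V\leq c_1^j\;V\cdot\bfM\leq c_2\,t.$$
Choose $c_0$ such that $K_Y+c_0H$ is globally generated, and set
$l:=\lfloor(t-c_0)/N\rfloor$. For $t$ large, we have $l\geq t/(2N)$ and $Y$ is cut
out by forms of degree $l$. Let $\Sigma\subset Y$ be the zero set of all the forms
of degree $l$ vanishing on $V$, and $S$ an irreducible component of $\Sigma$
containing $V$.

We claim that $S\neq V$. Otherwise, $j$ general hyperplanes cut $V$ in a finite
set $\Gamma$ which avoids the other components of $\Sigma$. Then $\Gamma$ consists
of isolated zeroes of forms of degree $l$. By Lemma \ref{isolated} it is separated
by $(t+j-c_0)H$, and so also by $(K_Y+(t+j)H)|_G=K_G+jH$. This contradicts Lemma
\ref{residue}(2) applied to $G$. Hence $\sigma:=\dim S\geq j+1$.

We now bound $S$ by means of its Hilbert function $h_S$. The same forms of degree
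$l$ vanish on $S$ and on $V$. The $l$-th Veronese image of $V$ spans a projective
space of dimension $h_V(l)-1$, and its degree exceeds its codimension in this
space. Therefore
\begin{equation}\label{upper}
h_S(l)=h_V(l)\leq l^j\deg V+j\leq c_3\,l^{j+1}.
\end{equation}
Let $e:=\deg S$. Unless $S=\P^N$, a general projection maps $S$ onto a
hypersurface of degree $e$ in $\P^{\sigma+1}$. So in all cases
\begin{equation}\label{lower}
h_S(l)\geq\sum_{i=0}^{\min\{e-1,\,l\}}\binom{l-i+\sigma}{\sigma}
\geq\min\{e,\,l/2\}\,\frac{(l/2)^\sigma}{\sigma!}.
\end{equation}
For $t$ large, \eqref{upper} and \eqref{lower} force $\sigma=j+1$ and $e\leq e_0$.

Theorem \ref{benoist} now shows that the cycle cut by $G$ on $S$ is exactly $V$,
so that $V\cdot\bfM=t\,S\cdot H\cdot\bfM$. Let $\Xi\subset Y$ be the set attached
to $(H,\bfM)$ in Lemma \ref{basic}(1). It contains only countably many prime
divisors, so $G\not\subset\Xi$, and hence $V\not\subset\Xi$. We conclude that
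$S\cdot H\cdot\bfM\geq\omega_Y(H,\bfM)$, as desired.
\end{proof}

The next statement contains the exchange argument described in the Introduction.
In order to treat both parts of Theorem \ref{general} together, we agree that
\begin{equation}\label{convention}
\omega_{Y'}(\bfM):=\cg(Y')\quad\text{if $\bfM$ is the empty sequence.}
\end{equation}

\begin{proposition}\label{exchange}
Let $Y$ be a smooth projective variety of dimension $d$, with $2\leq d\leq n$. Let
$L$ be globally generated, $Y'\in|L|$ smooth and irreducible, and assume that $L$
is $W$-wide at some point of $Y'$. Then, for every sequence $\bfM$ of $j$ nef line
bundles on $Y$ with $0\leq j\leq d-1$,
\begin{equation}\label{step}
\omega_{Y'}(\bfM)\geq\gamma\,\min\{\omega_Y(L,\bfM),\ \omega_{Y'}(L,\bfM)\}.
\end{equation}
\end{proposition}

\begin{proof}
Call $p\in Y'$ \emph{good for $(Y,Y')$} if $L$ is $W$-wide at $p$ and
$\omega_{Y,p}(L)\geq\min\{\omega_Y(L),\omega_{Y'}(L)\}$. By Lemma \ref{basic}(2),
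a very general point of $Y'$ is good.

Suppose that $j=0$, and take a covering family on $Y'$ whose general fiber has
gonality $r=\cg(Y')$. On a very general fiber, all but countably many points lie
in $U$ and have a good image. So a very general fiber of a map of degree $r$ from
this curve to $\P^1$ gives a set $\Gamma$ of $r$ good points. By Lemma
\ref{residue}(1), it is not separated by $K_{Y'}=(K_Y+L)|_{Y'}$, and hence not by
$K_Y+L$. Proposition \ref{separation} now gives \eqref{step}.

If $j=d-1$, then $\omega_{Y'}(\bfM)=Y'\cdot\bfM=\omega_Y(L,\bfM)$ and there is
nothing to prove.

For $1\leq j\leq d-2$ we use induction on $j$. By Lemma \ref{basic}(3), together
with monotonicity and homogeneity, we may assume that all the $M_i$'s are very
ample. Set $\bfM':=(M_1,\ldots,M_{j-1})$. If $j=1$, fix also a covering family of
curves $\cV\to B$, $\ev:\cV\to Y'$, computing $\omega_{Y'}(M_1)$.

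Embed $Y$ by $M_j$, and let $G\subset Y$ and $G'=G\cap Y'$ be the sections by a
very general hypersurface of large degree $t$. Both are smooth and irreducible,
$G'$ belongs to the linear system of $L|_G$, and $L|_G$ is $W$-wide at some point
of $G'$. The bundle $L$ is big on $Y$ and on $Y'$, so Proposition \ref{large}
gives
\begin{equation}\label{restrict}
\omega_G(L,\bfM')=t\,\omega_Y(L,\bfM),\qquad
\omega_{G'}(L,\bfM')=t\,\omega_{Y'}(L,\bfM).
\end{equation}
It is then enough to show that
\begin{equation}\label{goal}
t\,\omega_{Y'}(\bfM)\geq\gamma\,\min\{\omega_G(L,\bfM'),\ \omega_{G'}(L,\bfM')\}.
\end{equation}
If $j\geq2$, the left hand side is at least $\omega_{G'}(\bfM')$ by Lemma
\ref{cut}(2), and \eqref{goal} follows from the inductive hypothesis for
$(G,G')$.

Let $j=1$. As $\dim Y'\geq2$, the divisor $\cG:=\ev^*G'$ is smooth and irreducible
by Bertini's theorems (\cite[Theorem 3.3.1]{Laz04}). It meets $U$, so it dominates
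$G'$. It has degree $r:=t\,\omega_{Y'}(M_1)>0$ on the fibers $\cV_b$, so
$\cG\to B$ is surjective and generically finite. Consider the points of $\cG$
which lie outside $U$, or at which $\cG\to B$ is not \'etale, or whose image is not
good for $(G,G')$. They are contained in countably many proper closed subsets of
$\cG$, none of which dominates $B$. Hence, for $b$ very general,
$\Gamma:=\ev(\cG\cap\cV_b)$ consists of $r$ points which are good for $(G,G')$,
and Lemma \ref{residue}(2) applies to it. So $\Gamma$ is not separated by
$K_{Y'}+G'$, and therefore not by $K_Y+L+G$.

As $L$ is nef and big, $H^1(Y,K_Y+L)=0$ by the Kawamata--Viehweg theorem. So the
restriction
$$H^0(Y,K_Y+L+G)\longrightarrow H^0(G,K_G+L|_G)$$
is onto, and $K_G+L|_G$ does not separate $\Gamma$ either. Proposition
\ref{separation} applied to $G$ gives
$r\geq\gamma\min\{\omega_G(L),\omega_{G'}(L)\}$, which is \eqref{goal}.
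\end{proof}

\begin{corollary}\label{onestep}
Under the hypotheses of Proposition \ref{exchange}, and with $\kappa$ as in
\eqref{kappa}, we have $\omega_{Y'}(\bfM)\geq\kappa\,\omega_Y(L,\bfM)$.
\end{corollary}

\begin{proof}
Let $\bfM_i$ be the sequence obtained by adding $i$ copies of $L$ to $\bfM$, and
put $a_i:=\omega_{Y'}(\bfM_i)$ and $b_i:=\omega_Y(L,\bfM_i)$. For $0\leq i<d-j$ we
have $a_i\geq\gamma\min\{b_i,a_{i+1}\}$ by \eqref{step}, and $b_i\geq W^ib_0$ by
Lemma \ref{cut}(1). Since $a_{d-j}=+\infty$, we get
$$a_0\geq\Big(\min_{0\leq i\leq n-1}\gamma\,(\gamma W)^i\Big)\,b_0.$$
By \eqref{gammabounds}, the minimum is at least $\gamma^n\geq n^{-2n^2}$. If
$W\leq n^4$, this is $\kappa$. If $W>n^4$, then $\gamma\geq1/4$ and
$\gamma W\geq1$, so the minimum equals $\gamma$, which is also at least
$1-n^2/\sqrt W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
A product of $n$ nef and big classes on $X$ is positive
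(\cite[Theorem 1.6.1]{Laz04}). Suppose that $Y_{i-1}$ is irreducible. Its class is
$L_1\cdots L_{i-1}$, so $L_i$ is big on it. As $\dim Y_{i-1}\geq2$, the
Kawamata--Viehweg theorem gives $H^1(Y_{i-1},L_i^{-1})=0$. So $Y_i$ is nonempty and
connected, and being smooth it is irreducible.

We check that $L_i|_{Y_{i-1}}$ is $W$-wide at some point of $Y_i$. If $W>1$ this
follows from the hypothesis by restriction. If $W=1$, take $H=L_i|_{Y_{i-1}}$ and
$E=0$. The divisor $Y_i$ is a union of fibers of $\phi_H$, and $H$ is big on
$Y_i$, so a general point of $Y_i$ is isolated in its fiber.

Corollary \ref{onestep} then applies to each pair $(Y_{i-1},Y_i)$, and gives
$$\omega_{Y_i}(L_{i+1},\ldots,L_k,\bfM)\geq
\kappa\;\omega_{Y_{i-1}}(L_i,\ldots,L_k,\bfM),\qquad i=1,\ldots,k.$$
Together these inequalities prove (2). By \eqref{convention}, they prove (1) when
$\bfM$ is empty.
\end{proof}

\section{Proof of Theorem \ref{sparse} and Corollary \ref{width}}\label{secsparse}

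We use the standard facts on toric varieties in \cite{CLS11}. Let $X\supset\T$ be
a smooth projective toric variety, with invariant prime divisors $D_\rho$ and
primitive ray generators $u_\rho$. If its fan refines the normal fan of an
$n$-dimensional integral polytope $P$, then
\begin{equation}\label{DP}
D_P:=-\sum_\rho\Big(\min_{b\in P}\langle u_\rho,b\rangle\Big)D_\rho
\end{equation}
is big and globally generated. Its sections are the Laurent polynomials supported
in $P$, and the morphism that they define has finite fibers on $\T$. We assume
that the fan refines the normal fans of $P_1,\ldots,P_k$, and set
$L_i:=\cO_X(D_{P_i})$ and $\bfL=(L_1,\ldots,L_k)$.

A surjection $\pi:\Z^n\to\Z^k$ is the restriction of characters to a
$k$-dimensional subtorus $\T_\pi\subset\T$, and every such subtorus arises in this
way. If $V_\pi\subset X$ is the closure of a coset of $\T_\pi$, then Bernstein's
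theorem \cite{Ber75}, applied to general sections of the $L_i$'s, gives
\begin{equation}\label{bernstein}
V_\pi\cdot\bfL=MV\big(\pi(P_1),\ldots,\pi(P_k)\big)>0.
\end{equation}
The next result says that no subvariety meeting the torus has a smaller degree
than all of these. For $k=1$, compare with \cite{LS23}.

\begin{proposition}\label{toric}
We have $\omega_X(\bfL)=\mw(P_1,\ldots,P_k)$.
\end{proposition}

\begin{proof}
By Lemma \ref{basic}(1), $\omega_X(\bfL)$ can be computed at a point of $\T$. So
\eqref{bernstein} gives the inequality $\leq$. For the converse, let $V$ be a
$k$-dimensional subvariety meeting $\T$, and $\T'$ the identity component of its
stabilizer in $\T$. We have $\dim\T'\leq k$, and if equality holds then $V$ is
some $V_\pi$. It is then enough to show that, if $\dim\T'<k$, there is a
$k$-dimensional subvariety $V'$ meeting $\T$, with a stabilizer of larger
dimension, such that $V'\cdot\bfL\leq V\cdot\bfL$.

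The quotient $(V\cap\T)/\T'$ is a closed subvariety of positive dimension of the
torus $\T/\T'$. A branch at infinity of a curve in it is a point over $\C((s))$
with a nonzero vector of orders. As $\T\to\T/\T'$ splits, it lifts to a point
$x(s)$ of $V\cap\T$ over $\C((s))$. Let $u\in\Z^n$ be the vector of orders of
$x(s)$. The one-parameter subgroup $s^u=(s^{u_1},\ldots,s^{u_n})$ is not contained
in $\T'$, and $s^{-u}x(s)$ has a limit $x_0\in\T$ as $s\to0$. Hence the effective
cycle $\lim_{s\to0}s^{-u}V$ has a component $V'$ through $x_0$. This cycle is
invariant under the connected group generated by $\T'$ and $s^u$, and so is $V'$.
The cycle is rationally equivalent to $V$ and the $L_i$'s are nef, so
$V'\cdot\bfL\leq V\cdot\bfL$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sparse}]
Fix $\pi$ attaining the mixed width. Refining the fan if necessary, we may assume
that $\T\to\T/\T_\pi\simeq(\C^*)^{n-k}$ extends to a morphism
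$\psi:X\to(\P^1)^{n-k}$. For part (2), we also assume that the fan refines the
normal fans of the $Q_i$'s.

Let $Y_i\subset X$ be the zero scheme of the sections $f_1,\ldots,f_i$ of
$L_1,\ldots,L_i$. On the orbit of a cone having $u$ in its relative interior,
these sections restrict to $f_1^u,\ldots,f_i^u$. By nondegeneracy, $Y_i$ is smooth
of codimension $i$ and transversal to all the orbits. In particular $Z=Y_k\cap\T$
is dense in $Y_k$. By Theorem \ref{general}, it is irreducible.

A general fiber of $\psi$ is reduced and equal to the closure of a coset of
$\T_\pi$. By \eqref{bernstein} and the projection formula, the restriction
$\psi|_{Y_k}$ is dominant of degree $V_\pi\cdot\bfL=w$. Together with
\eqref{cgirr}, this gives the upper bounds in (1). The lower bound follows from
Theorem \ref{general}(1) with $W=1$, and Proposition \ref{toric}.

For (2), consider the $\R$-divisor
$$E_i:=D_{P_i}-WD_{Q_i}+\sum_\rho\langle u_\rho,\delta_i\rangle D_\rho.$$
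By \eqref{DP}, its coefficient along $D_\rho$ is the minimum of
$\langle u_\rho,\cdot\rangle$ on $\delta_i+WQ_i$ minus its minimum on $P_i$. So
$E_i$ is effective, and its support misses $\T$. The last sum is numerically
trivial, hence $L_i\equiv WD_{Q_i}+E_i$ is $W$-wide at every point of $\T$.
Theorem \ref{general}(1) and Proposition \ref{toric} give $\cg(Z)\geq\kappa^kw$,
and $\kappa^k\geq1-kn^2/\sqrt W$ by Bernoulli's inequality.
\end{proof}

\begin{proof}[Proof of Corollary \ref{width}]
Set $W:=\ell/(n\cdot n!)$. If $W<1$ the lower bound is negative, so assume that
$W\geq1$. The lattice width of $P_i$ is the first minimum of the polar body of
$P_i-P_i$. By Mahler's transference theorem
(\cite[Chapter VIII, Theorem VI]{Cas59}), its product with the last minimum of
$P_i-P_i$ is at most $n!$. So there are linearly independent
$b_1,\ldots,b_n\in\Z^n$ such that $P_i$ contains a translate of each segment
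$(\ell/n!)[0,b_j]$. By convexity it contains the average of these $n$ segments,
which is a translate of $WQ_i$ with $Q_i:=[0,b_1]+\ldots+[0,b_n]$. We conclude by
Theorem \ref{sparse}(2), since $kn^2/\sqrt W\leq C_n/\sqrt\ell$.
\end{proof}

\end{document}
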